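\documentclass{article}

\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Div}{div}
\newcommand{\id}{\mathrm{id}}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}

\title{Non-uniqueness for the prescribed Ricci curvature equation on every closed manifold of dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $M$ be a closed manifold of dimension at least~3, and let $\bar g$ be a metric on $M$ with positive-definite or negative-definite Ricci curvature. For every $N$, we construct $N$ pairwise non-homothetic metrics with one and the same definite Ricci tensor. Up to isometry, they are arbitrarily close to $\bar g$ in the $C^1$ topology. Consequently, the Ricci curvature fails to determine the geometry on every closed manifold of dimension at least~3. On spheres, it fails to do so even among Ricci-positive metrics $C^1$-close to the round one. We also show that, for an open set of positive-definite tensor fields $T$ on the sphere, the equation $\Ric(g)=cT$ is solvable with $N$ different constants~$c$.
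\\~\\
{\bf Keywords:} Prescribed Ricci curvature, non-uniqueness, harmonic diffeomorphism, bifurcation, gluing.
\\~\\
{\bf 2020 Mathematics Subject Classification:} 53C21, 53C43, 58E07.
\end{abstract}

\section{Introduction}

Consider a closed connected manifold $M$ of dimension $n\ge3$ and a symmetric $(0,2)$-tensor field $T$ on it. Following Hamilton~\cite{H84} and DeTurck~\cite{D85}, one states the prescribed Ricci curvature problem on $M$ as the equation
\begin{align}\label{PRC}
\Ric(g)=cT
\end{align}
for a Riemannian metric $g$ and a constant $c>0$. Surveys may be found in~\cite[Chapter~5]{B87} and~\cite{BP19}. This paper is about the uniqueness half of the problem. Does the Ricci tensor determine the metric up to scaling? Does $T$ determine~$c$?

The first question goes back to DeTurck and Koiso~\cite{DK84} and to Hamilton~\cite{H84}. According to~\cite{DK84}, a positive Einstein metric with nonnegative sectional curvature shares its Levi-Civita connection with every metric that has the same Ricci tensor. Near the round metric on the sphere, the solution of~\eqref{PRC} is unique up to scaling; see~\cite[Theorem~5.1]{H84}, and~\cite{D85} for other Einstein metrics. Uniqueness theorems in the presence of boundary data were proven by Pulemotov in~\cite{P11,P13}. For instance, by~\cite{P13}, an invariant solution near a principal orbit of a cohomogeneity one manifold is determined, under a standard assumption on the isotropy, by the two fundamental forms of that orbit.

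The counterexamples to uniqueness that we are aware of rely on special structure. Ricci-flat metrics and products are the obvious ones. Yau's theorem~\cite{Y78} provides K\"ahler metrics with equal Ricci forms in different K\"ahler classes. Lauret and Will~\cite{LW} and Pulemotov and Ziller~\cite{PZ} found homogeneous examples, and~\cite{LW} raises the question of which Ricci-positive metrics are determined by their Ricci tensors. On $\mathbb S^3$, distinct left-invariant metrics may have equal degenerate Ricci tensors or proportional indefinite ones. For positive-definite $T$, however, the left-invariant solution of~\eqref{PRC} is unique up to scaling; see~\cite{H84,Bu19,LW}.

We will show that non-uniqueness requires no symmetry, no special holonomy and no degeneracy of the Ricci tensor. It occurs on every $M$, with arbitrarily high multiplicity, $C^1$-close to every metric of definite Ricci curvature. The precise statements are Theorems~\ref{thm_main} and~\ref{thm_c}.

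\section{Main results}\label{sec_results}

Metrics and tensor fields are smooth unless we specify otherwise. A symmetric $(0,2)$-tensor field is \emph{definite} if it is positive-definite everywhere or negative-definite everywhere. Two metrics $g$ and $g'$ are \emph{homothetic} if $\psi^*g=\lambda g'$ for a diffeomorphism $\psi$ and a number $\lambda>0$.

\begin{theorem}\label{thm_main}
Let $\bar g$ be a metric on $M$ with definite Ricci curvature. Given an integer $N\ge2$ and a number $\eta>0$, there exist pairwise non-homothetic metrics $g_1,\ldots,g_N$ on $M$ such that
\begin{align*}
\Ric(g_1)=\cdots=\Ric(g_N).
\end{align*}
Their common Ricci tensor is definite and has the same sign as $\Ric(\bar g)$. Each $g_a$ is isometric to a metric whose $C^1$ distance from $\bar g$ is less than~$\eta$.
\end{theorem}

Lohkamp proved that metrics of negative Ricci curvature exist on every $M$ and form a $C^0$-dense subset of the space of all metrics; see~\cite{L94,L95}. This yields the following consequence.

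\begin{corollary}
For every $N$, every closed connected manifold of dimension at least~3 carries $N$ pairwise non-homothetic metrics with the same negative-definite Ricci tensor. Up to isometry, they can be placed in any $C^0$ neighbourhood of any metric. If the manifold admits positive Ricci curvature, it also carries $N$ pairwise non-homothetic metrics with the same positive-definite Ricci tensor.
\end{corollary}

Our second result deals with the constant in~\eqref{PRC}. Denote by $\mathcal N(g)$ the kernel of the linearization $D\Ric_g$. It always contains the line~$\R g$.

\begin{theorem}\label{thm_c}
In the situation of Theorem~\ref{thm_main}, assume $\mathcal N(\bar g)=\R\bar g$. There is a nonempty $C^\infty$-open set of definite tensor fields $T$ for which~\eqref{PRC} has solutions $(g_1,c_1),\ldots,(g_N,c_N)$ with pairwise distinct $c_1,\ldots,c_N$. Each $g_a$ is isometric to a metric whose $C^1$ distance from $\bar g$ is less than~$\eta$.
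\end{theorem}

\begin{example}
Let $\bar g$ be the metric of the unit sphere $\mathbb S^n$. By the linearized Bianchi identity, every $\kappa\in\mathcal N(\bar g)$ is annihilated by the Lichnerowicz Laplacian. This means $\nabla^*\nabla\kappa+2n\kappa-2(\tr\kappa)\bar g=0$, so $\kappa\in\R\bar g$. Both theorems therefore apply. In particular, Hamilton's local uniqueness theorem does not extend to Ricci-positive metrics isometric to ones $C^1$-close to~$\bar g$, even for $n=3$.
\end{example}

\begin{remark}
The assumption $n\ge3$ is necessary. Two metrics with the same definite Ricci tensor on a closed surface are conformal, and the logarithm of the conformal factor is harmonic.
\end{remark}

\begin{remark}
Our results do not settle the existence half of the problem, i.e., whether~\eqref{PRC} is solvable for every positive-definite $T$ on a manifold that admits positive Ricci curvature.
\end{remark}

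\begin{remark}
Let us describe the proofs and the ideas they borrow. If~\eqref{PRC} holds, the identity map from $(M,g)$ to $(M,\pm T)$ is harmonic; see~\cite{DK84,H84}. We exhibit a compactly supported perturbation of a flat metric on $\R^n$ that is the target of two harmonic diffeomorphisms with the same asymptotics and different energies. The argument uses bifurcation and a second-order formula of the type familiar from small-amplitude homogenization; cf.~\cite{T90}. We then insert $N$ tiny perturbations of this kind into a Ricci tensor. Each of them acts as a switch with two positions, and every setting of the switches produces a solution of~\eqref{PRC}. Here, we treat a diffeomorphism as an additional unknown, which is DeTurck's device (see~\cite[Chapter~5]{B87} and~\cite{P11}), and we use the standard method of gluing in weighted H\"older spaces (cf.~\cite{AP06}). Finally, we adjust the sizes of the switches to make the constants $c$ agree.
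\end{remark}

\section{The proofs}

We write $\Sc_g$ for the scalar curvature of $g$, $\delta_g$ for the negative of the divergence, and $\delta_g^*$ for its formal adjoint. Set
\begin{align*}
\Gamma_gB=B-\tfrac12(\tr_gB)g.
\end{align*}
Since $n\ge3$, the operator $\Gamma_g$ is invertible. The contracted Bianchi identity reads $\delta_g\Gamma_g\Ric(g)=0$. When we speak of distances, curvature or isometries of a definite tensor field $T$, we refer to the Riemannian metric~$\pm T$.

\subsection{Preparatory material}

Our first task is to dispose of symmetries. Given a definite $T$, consider the functions $s_k=\Delta_T^k\Sc_T$ for $k=0,\ldots,n-1$. Let $\mathcal O$ be the set of metrics $g$ such that $T=\Ric(g)$ is definite and $ds_0,\ldots,ds_{n-1}$ are linearly independent at some point.

\begin{lemma}\label{lem_generic}
The set $\mathcal O$ is open and dense, in the $C^\infty$ topology, among metrics with definite Ricci curvature. If $g\in\mathcal O$, then the isometry group of $\Ric(g)$ is finite, and $g$ has no nonzero Killing fields.
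\end{lemma}

\begin{proof}
Openness is clear. Fix coordinates centred at $o\in M$. The determinant of $ds_0,\ldots,ds_{n-1}$ at $o$ is a rational function of a finite jet of $g$ at~$o$. To prove density, it suffices to show that this function is not identically zero. Take any positive-definite $T$ near $o$. Multiplying $T$ by $1+w$, where $w$ is a homogeneous polynomial of degree $2k+3$, we can give $ds_k(o)$ an arbitrary value without changing $ds_j(o)$ for $j<k$. Hence the differentials are independent at $o$ for some~$T$. By DeTurck's theorem~\cite{D81}, a tensor field nondegenerate at $o$ is the Ricci curvature of a metric near~$o$. Density follows.

If $g\in\mathcal O$, the functions $s_k$ form a coordinate system on an open set, and isometries of $\Ric(g)$ preserve them. An isometry uniformly close to the identity thus fixes an open set pointwise and must be the identity. The isometry group is therefore discrete and, being compact, finite. It contains the isometry group of~$g$.
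\end{proof}

Fix $g_0\in\mathcal O$, and put $T_0=\Ric(g_0)$ and $\delta_0=\delta_{g_0}$. Given a symmetric $(0,2)$-tensor field $h$ and a vector field $Z$, both of class $C^{2,\alpha}$ with $\alpha\in(0,1)$, denote
\begin{align*}
g=g_0+h,\qquad \varphi(x)=\exp_xZ(x).
\end{align*}
The exponential map here belongs to an auxiliary metric. For a definite $T$, define $\mathcal P(h,Z,c;T)=(\mathcal P_1,\mathcal P_2,\mathcal P_3)$ by
\begin{align*}
\mathcal P_1&=\Gamma_g(\Ric(g)-c\varphi^*T)+\delta_0^*\delta_0h,\\
\mathcal P_2&=\delta_g\Gamma_g(\varphi^*T),\qquad
\mathcal P_3=\int_M\tr_{g_0}h\,dV_{g_0}.
\end{align*}
One has $\mathcal P_2=-T(\tau(\varphi),d\varphi(\cdot))$, where $\tau(\varphi)$ is the tension field of $\varphi:(M,g)\to(M,\pm T)$. The Bianchi identity gives
\begin{align}\label{Bianchi}
\delta_g\mathcal P_1+c\mathcal P_2=\delta_g\delta_0^*\delta_0h.
\end{align}

Assume that $\varphi$ is a diffeomorphism and $h$ is small in $C^1$. The system $(\mathcal P_1,\mathcal P_2)$ is of second order, and its principal symbol is block-diagonal. At a unit covector $\zeta$, the block acting on $Z$ is a bundle isomorphism independent of~$\zeta$. When $h=0$, the other block is
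\begin{align*}
\kappa\mapsto\tfrac12\big(\kappa^\perp-(\tr\kappa^\perp)g_0^\perp\big)
+\tfrac12\big(\zeta\otimes\kappa(\zeta,\cdot)+\kappa(\zeta,\cdot)\otimes\zeta\big),
\end{align*}
where $\perp$ means restriction to the orthogonal complement of~$\zeta$. This map is symmetric and, because $n\ge3$, invertible. Thus, the system is elliptic, and the derivative $D\mathcal P$ with respect to $(h,Z,c)$ is Fredholm of index~0.

\begin{lemma}\label{lem_gauge}
Suppose $\mathcal P(h,Z,c;T)=0$, where $\varphi$ is a diffeomorphism, $c>0$, and $\|h\|_{C^1}$ is less than a constant depending only on~$g_0$. Then $g$ and $\varphi$ are smooth, and
\begin{align*}
\Ric(\varphi_*g)=cT.
\end{align*}
The kernel of $D\mathcal P$ at this solution is isomorphic to $\mathcal N(g)/\R g$, and the $c$-component of each of its elements vanishes.
\end{lemma}

\begin{proof}
Smoothness follows from ellipticity. As $g_0$ has no Killing fields, the operator $\delta_0\delta_0^*:H^2\to L^2$ is invertible. So is its small perturbation $\delta_g\delta_0^*$. Likewise, $\delta_0\delta_g^*:H^1\to H^{-1}$ is invertible. Formula~\eqref{Bianchi} now implies $\delta_0h=0$, whence $\Ric(g)=c\varphi^*T$.

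Represent a variation of $\varphi$ as $d\varphi(X)$. If $(\dot h,X,\dot c)$ lies in the kernel of $D\mathcal P$, the linearization of~\eqref{Bianchi} gives $\delta_0\dot h=0$. Therefore, $\kappa=\dot h-\mathcal L_Xg$ satisfies $D\Ric_g(\kappa)=\dot c\,\varphi^*T$. The trace of the left-hand side is a divergence. Integrating it, we obtain $\dot c=0$ and $\kappa\in\mathcal N(g)$. Conversely, let $\kappa\in\mathcal N(g)$. There is exactly one pair $(X,\lambda)$ such that $\dot h=\kappa+\mathcal L_Xg+\lambda g$ obeys $\delta_0\dot h=0$ and $\int_M\tr_{g_0}\dot h\,dV_{g_0}=0$. The triple $(\dot h,X,0)$ is annihilated by $D\mathcal P_1$ and $D\mathcal P_3$. By~\eqref{Bianchi}, it is also annihilated by $D\mathcal P_2$.
\end{proof}

The next lemma will allow us to assume that $D\mathcal P$ is invertible.

\begin{lemma}\label{lem_alt}
Let $\mathcal U\subset\mathcal O$ be a nonempty open set with $\mathcal N(g)\ne\R g$ for all $g\in\mathcal U$. There are infinitely many pairwise non-homothetic metrics with the same Ricci tensor, each isometric to an element of~$\mathcal U$.
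\end{lemma}

\begin{proof}
Choose $g_0\in\mathcal U$ to minimize $d=\dim\mathcal N(g_0)-1\ge1$. We claim that the derivative of $\mathcal P$ at $(0,0,1;T_0)$ with respect to all four arguments attains every smooth value $(e_1,e_2,e_3)$. Indeed, pick $\dot h$ with
\begin{align*}
\delta_0\delta_0^*\delta_0\dot h=\delta_0e_1+e_2,\qquad \int_M\tr_{g_0}\dot h\,dV_{g_0}=e_3.
\end{align*}
Next, pick $\dot T$ to make the first component equal to $e_1$. The second one equals $e_2$ by~\eqref{Bianchi}.

Thus, there are smooth $B_1,\ldots,B_d$ such that the solutions of
\begin{align*}
\mathcal P\Big(h,Z,c;T_0+\sum_i\lambda_iB_i\Big)=0
\end{align*}
near $(h,Z,c,\lambda)=(0,0,1,0)$ form a connected $d$-dimensional manifold~$\Sigma$. Elliptic estimates show that, after shrinking $\Sigma$, all the corresponding metrics $g$ lie in~$\mathcal U$. By Lemma~\ref{lem_gauge} and the minimality of $d$, the kernel of $D\mathcal P$ has dimension at least $d$ at every point of~$\Sigma$. It must then coincide with the tangent space of~$\Sigma$. We conclude that $\lambda=0$ and $c=1$ on $\Sigma$, so all the metrics $\varphi_*g$ have Ricci curvature~$T_0$. Along a regular curve in $\Sigma$ through the base point, the derivative of $\varphi_*g$ is not in $\R g_0$. Normalizing the volume, we obtain infinitely many distinct metrics. Two of them can be homothetic only through an isometry of $T_0$, and there are finitely many of those.
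\end{proof}

\subsection{Proof of Theorems~\ref{thm_main} and~\ref{thm_c} (less the key lemmas)}

We begin with a model problem on $\R^n$. Let $G_0$ be a constant positive-definite symmetric matrix. Suppose $K$ is a smooth compactly supported field of symmetric matrices such that $G=G_0+K$ is positive-definite. Denote by $\mathcal H$ the completion of $C_c^\infty(\R^n,\R^n)$ in the norm $\|\nabla\cdot\|_{L^2}$.

A \emph{model solution} for $K$ is a diffeomorphism $\Phi=\id+Y$ of $\R^n$, with $Y\in\mathcal H$, that is harmonic as a map from Euclidean space to $(\R^n,G)$. The components of $Y$ are harmonic functions outside a compact set. Hence
\begin{align}\label{decay}
|\nabla^kY(x)|\le C_k(1+|x|)^{2-n-k},\qquad k=0,1,\ldots.
\end{align}
Model solutions are critical points of the energy
\begin{align}\label{energy}
E_K(\Phi)=\int_{\R^n}\sum_{i=1}^n\big(G_0(\partial_iY,\partial_iY)+K(\Phi)(\partial_i\Phi,\partial_i\Phi)\big)\,dx.
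\end{align}
We call $\Phi$ \emph{nondegenerate} if the second variation of $E_K$ at $\Phi$ has trivial kernel in~$\mathcal H$.

\begin{lemma}\label{lem_model}
For every $G_0$, there exists $K$ that admits two nondegenerate model solutions with different energies.
\end{lemma}

Assume now that $g_0\in\mathcal O$ and $\mathcal N(g_0)=\R g_0$. Let $\varsigma=\pm1$ be the sign of $T_0$, and set
\begin{align*}
\Theta=\varsigma\int_M\Sc_{g_0}dV_{g_0}>0.
\end{align*}
Take distinct points $p_1,\ldots,p_N\in M$ with disjoint $g_0$-normal coordinate charts around them. We choose the auxiliary metric to be Euclidean in these charts. For each $j$, fix a perturbation $K_j$ of the matrix $G_0=\varsigma T_0(p_j)$ as above. Given a small $\e>0$ and $t=(t_1,\ldots,t_N)$ in a fixed compact subset of $(0,\infty)^N$, put $\e_j=\e t_j$ and
\begin{align*}
T_{\e,t}=T_0+\varsigma\sum_{j=1}^NK_j(x/\e_j).
\end{align*}
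The $j$th summand is the tensor field whose components in the $j$th chart form the matrix $K_j(x/\e_j)$. Clearly, $\varsigma T_{\e,t}$ is positive-definite and uniformly equivalent to~$g_0$.

\begin{lemma}\label{lem_glue}
Let $\Phi_j$ be a nondegenerate model solution for $K_j$, where $j=1,\ldots,N$. For all small $\e$, the equation $\mathcal P(h,Z,c;T_{\e,t})=0$ has a solution, continuous in $t$, at which $\varphi$ is a diffeomorphism and $D\mathcal P$ is invertible. As $\e\to0$, the following statements hold uniformly in~$t$:
\begin{enumerate}
\item The tensor field $h$ tends to $0$ in $C^1$.
\item In the $j$th chart, the map $x\mapsto\e_j^{-1}\varphi(\e_jx)$ tends to $\Phi_j$ in $C^1_{\mathrm{loc}}(\R^n)$.
\item The constant $c$ satisfies
\begin{align}\label{c_exp}
c=1-\frac{\e^n}\Theta\sum_{j=1}^Nt_j^nE_{K_j}(\Phi_j)+o(\e^n).
\end{align}
\end{enumerate}
\end{lemma}

These two lemmas are proven in Sections~\ref{sec_model} and~\ref{sec_glue}. Let us deduce the theorems from them.

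\begin{proof}[Proof of Theorem~\ref{thm_main}]
Apply Lemma~\ref{lem_alt} to the intersection of $\mathcal O$ with a small $C^\infty$ neighbourhood of $\bar g$. Either the theorem follows at once, or this intersection contains a metric $g_0$ with $\mathcal N(g_0)=\R g_0$. Assume the latter.

Let $o$ be a point near which the invariants $s_k$ of $T_0$ are coordinates. Choose $p_1\ne o$ so that no nontrivial isometry of $T_0$ fixes it. Choose $p_2,\ldots,p_N\ne o$ outside the orbit of $p_1$ under the isometry group of~$T_0$. Lemma~\ref{lem_model} provides $K_j$ and nondegenerate model solutions $\Phi_j^\pm$ with
\begin{align*}
\omega_j=E_{K_j}(\Phi_j^+)-E_{K_j}(\Phi_j^-)>0.
\end{align*}
Set $t_j=(\tau_j/\omega_j)^{1/n}$, where $\tau_1,\ldots,\tau_{N-1}\in\big[\frac12,\frac32\big]$ and $\tau_N=1$. For $a=1,\ldots,N$, apply Lemma~\ref{lem_glue} with $\Phi_a^+$ at $p_a$ and with $\Phi_j^-$ at the remaining points. By Lemma~\ref{lem_gauge}, the resulting metric $g_a=\varphi_*(g_0+h)$ and constant $c_a$ obey $\Ric(g_a)=c_aT_{\e,t}$. Formula~\eqref{c_exp} yields
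\begin{align}\label{c_diff}
\Theta\e^{-n}(c_N-c_a)=\tau_a-1+o(1),\qquad a=1,\ldots,N-1.
\end{align}
The left-hand side is continuous in $(\tau_1,\ldots,\tau_{N-1})$. For small $\e$, it is negative when $\tau_a=\frac12$ and positive when $\tau_a=\frac32$. By the Poincar\'e--Miranda theorem, there exists $t=t(\e)$ with $c_1=\cdots=c_N$. The metrics $g_1,\ldots,g_N$ then have the same Ricci tensor. Each is isometric to a metric $C^1$-close to~$g_0$.

It remains to show that they are not homothetic for small $\e$. Denote $T_\e=T_{\e,t(\e)}$. We claim that $T_\e$ has no nontrivial isometries. First, observe that the metric $\varsigma T_0(p_1)+K_1$ on $\R^n$ is not flat. Otherwise, it would be isometric to the Euclidean one. In Euclidean coordinates on the target, the difference of $\Phi_1^+$ and $\Phi_1^-$ would be harmonic and would tend to~0 at infinity, so these maps would coincide.

Let $\psi_\e$ be isometries of $T_\e$ for a sequence $\e\to0$. The distance function of $T_\e$ converges uniformly to that of $T_0$. Hence a subsequence of $\psi_\e$ converges uniformly to an isometry $\psi$ of~$T_0$. The curvature of $T_\e$ blows up near $p_1$ and stays bounded away from $p_1,\ldots,p_N$. Thus, $\psi(p_1)\in\{p_1,\ldots,p_N\}$, which forces $\psi=\id$. Since $T_\e=T_0$ near $o$, the map $\psi_\e$ eventually preserves the coordinates $s_k$ near $o$ and equals the identity. The claim follows.

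A homothety between $g_a$ and $g_b$ preserves their Ricci tensor, so it must be the identity map. It therefore suffices to exclude that $g_a$ and $g_b$, with $a\ne b$, are proportional along a sequence $\e\to0$. If they were, statements~1 and~2 of Lemma~\ref{lem_glue} at $p_a$ would show that the push-forwards of the Euclidean metric by $\Phi_a^+$ and $\Phi_a^-$ are proportional. The map $(\Phi_a^+)^{-1}\circ\Phi_a^-$ would be a Euclidean similarity. By~\eqref{decay}, it would be the identity, contradicting $\omega_a>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_c}]
Suppose $\Ric(g)$ is definite and $\kappa\in\mathcal N(g)$. The linearized Bianchi identity expresses $\delta_g\Gamma_g\kappa$ algebraically in terms of~$\kappa$. Substituting this expression into $D\Ric_g(\kappa)=0$ produces an equation whose principal part is the Laplacian. By elliptic estimates, $\dim\mathcal N(g)$ is upper semicontinuous in~$g$. We can therefore find $g_0\in\mathcal O$ close to $\bar g$ with $\mathcal N(g_0)=\R g_0$. Repeat the construction above with fixed pairwise distinct $\tau_1,\ldots,\tau_N$. By~\eqref{c_diff}, the constants $c_a$ are distinct for small~$\e$. Because $D\mathcal P$ is invertible at each of the $N$ solutions, they persist under small perturbations of~$T_{\e,t}$.
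\end{proof}

\subsection{Proof of Lemma~\ref{lem_model}}\label{sec_model}

It will be convenient to take the inverse of $\Phi$ as the unknown. Fix an integer $s>\frac n2+1$, and let $\mathcal H^s$ be the space of $u\in\mathcal H$ with $\nabla u\in H^s(\R^n)$. For small $u\in\mathcal H^s$, the map $\Phi=(\id+u)^{-1}$ is a $C^2$ diffeomorphism. Put $P=I+\nabla u$, and let the dot stand for the Euclidean product of vectors or matrices. Changing variables in~\eqref{energy}, we find
\begin{align*}
E_K(u)=\int_{\R^n}\big(W(P)+K\cdot A(P)\big)\,dy,
\end{align*}
where
\begin{align*}
A(P)&=(\det P)\,P^{-1}(P^{-1})^{\mathsf T},\\
W(P)&=(\det P)\,G_0\cdot\big((P^{-1}-I)(P^{-1}-I)^{\mathsf T}\big).
\end{align*}
Since $H^s$ is a Banach algebra, the difference $E_K(u)-E_K(0)$ is real-analytic in $(u,K)\in\mathcal H^s\times H^s$. So is its $\mathcal H$-gradient, viewed as an element of $\mathcal H^s$. When $K$ is smooth and compactly supported, small critical points $u$ correspond to model solutions, and the two notions of nondegeneracy agree.

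Given vectors $a$ and $\nu$, a direct computation shows that, with $A=A(P)$,
\begin{align}\label{rank_one}
A\big(P+(Pa)\otimes\nu\big)=(1+a\cdot\nu)A-a\otimes A\nu-A\nu\otimes a+\frac{A\nu\cdot\nu}{1+a\cdot\nu}\,a\otimes a.
\end{align}
The function $W(P)-G_0\cdot A(P)$ is a linear combination of minors of $P$, so it is affine along such rank-one lines. In particular, the Euler--Lagrange system of $E_K$ is strongly elliptic.

The derivative of $A$ at $I$ sends $\nabla v$ to $(\Div v)I-\nabla v-(\nabla v)^{\mathsf T}$. Consequently, $u=0$ is critical for $E_K$ precisely when $K$ belongs to the linear space
\begin{align*}
\mathcal K=\Big\{K\in C_c^\infty\,\Big|\,\sum_j\partial_jK_{ij}=\tfrac12\partial_i\tr K,~i=1,\ldots,n\Big\}.
\end{align*}
For every compactly supported symmetric matrix field $H$, this space contains
\begin{align*}
\mathcal R(H)_{ij}=\Delta H_{ij}+\partial_i\partial_j\tr H-\sum_k(\partial_i\partial_kH_{kj}+\partial_j\partial_kH_{ki}),
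\end{align*}
where $\Delta=\sum_k\partial_k^2$. Given $K\in\mathcal K$, denote by $\mathcal I_K$ the second variation of $E_K$ at the identity. It is affine in $K$, and $\mathcal I_0$ is coercive on~$\mathcal H$. Computing it from~\eqref{energy}, we see that $\mathcal I_K$ is the sum of a coercive form and a compact one whenever $G_0+K$ is positive-definite.

\begin{lemma}\label{lem_unstable}
There is $K\in\mathcal K$ such that $G_0+K$ is positive-definite and $\mathcal I_K$ takes a negative value.
\end{lemma}

\begin{proof}
After a rotation, $G_0$ is diagonal, and its last entry $\gamma$ is the smallest. Choose a nonzero $\theta\in C_c^\infty(-1,1)$ with $|\theta|\le\frac\gamma8$ and a number $\mu\in\big(0,\frac\gamma2\big)$. Consider the negative functions
\begin{align*}
b_1=-\tfrac12(\gamma-\mu)+\theta,\qquad b_2=-\tfrac12(\gamma-\mu)-\theta
\end{align*}
of the variable $x_n$. The matrix
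\begin{align}\label{laminate}
G_0+\diag(b_1,b_2,0,\ldots,0,b_1+b_2)
\end{align}
is positive-definite, and its last entry is~$\mu$. Multiply $b_1$ and $b_2$ by a cut-off function with values in $[0,1]$, equal to~1 on $[-1,1]$ and supported in $(-2,2)$. Then add nonnegative functions supported in $(-4,-3)\cup(3,4)$ to achieve $\int b_i\,dx_n=\int x_nb_i\,dx_n=0$. Both operations keep~\eqref{laminate} positive-definite. Now $b_i=H_i''$ with $H_i\in C_c^\infty(\R)$.

Let $\chi\in C_c^\infty(\R^{n-1},[0,1])$ equal~1 near the origin, and define
\begin{align*}
K=\mathcal R\big(\chi(x_1/L,\ldots,x_{n-1}/L)\diag(H_1,H_2,0,\ldots,0)\big).
\end{align*}
Then $K=\chi\diag(b_1,b_2,0,\ldots,0,b_1+b_2)+O(1/L)$. For large $L$, the field $G=G_0+K$ is positive-definite and coincides with~\eqref{laminate} on the cube $(-1,1)^n$. Its trace is constant there. If $Y=(w,0,\ldots,0,z)$ is supported in this cube, formula~\eqref{energy} gives
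\begin{align*}
\tfrac12\mathcal I_K(Y,Y)=\int\big(\mu|\nabla z|^2+G_{11}|\nabla w|^2+2\theta'z\,\partial_1w\big)\,dx.
\end{align*}
Note that $G_{11}\le(G_0)_{11}$ on the cube. Fix $w$ with $\theta'\partial_1w\not\equiv0$, and put $z=-C\theta'\partial_1w$. The integral is negative if we first take $C$ large and then $\mu$ small.
\end{proof}

Call $K\in\mathcal K$ \emph{marginal} if $G_0+K$ is positive-definite and $\mathcal I_K$ is nonnegative with nontrivial kernel. There is a marginal field on the segment from~0 to the field of Lemma~\ref{lem_unstable}. Choose a marginal $K_*$ whose kernel $V$ has the least possible dimension, say~$d$. By elliptic regularity, $V\subset\mathcal H^s$. The form $\mathcal I_{K_*}$ is coercive on the orthogonal complement $V^\perp$ of $V$ in~$\mathcal H$.

We perform the Lyapunov--Schmidt reduction. For $\xi$ in a small ball of $V$ and $K$ near $K_*$ in $H^s$, there is a unique small $v(\xi,K)\in V^\perp\cap\mathcal H^s$ such that the first variation of $E_K$ at $\xi+v(\xi,K)$ vanishes on~$V^\perp$. The function
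\begin{align*}
f_K(\xi)=E_K(\xi+v(\xi,K))-E_K(0)
\end{align*}
is analytic in $(\xi,K)$. Its critical points correspond to those of $E_K$. At such a point, the Hessians of $f_K$ and $E_K$ have isomorphic kernels, and one is nonnegative if and only if the other is. If $K\in\mathcal K$, then $f_K$ and $df_K$ vanish at~0.

Denote $u_\xi=\xi+v(\xi,K_*)=\xi+O(|\xi|^2)$, $P_\xi=I+\nabla u_\xi$ and $A_\xi=A(P_\xi)$. Expanding in a parameter $\delta$, we obtain
\begin{align}\label{expansion}
f_{K_*+\delta B}(\xi)=f_{K_*}(\xi)+\delta\int B\cdot(A_\xi-I)\,dy+\delta^2m_B(\xi)+O(\delta^3),
\end{align}
where
\begin{align}\label{m_def}
m_B(\xi)=\min_{v\in V^\perp}\bigg(\int B\cdot DA(P_\xi)\nabla v\,dy+\frac12D^2E_{K_*}(u_\xi)(v,v)\bigg).
\end{align}
Two observations about the first-order term will be needed. The function
\begin{align*}
q(\xi)=\int K_*\cdot(A_\xi-I)\,dy
\end{align*}
has a critical point at~0. Its Hessian there is the restriction of $\mathcal I_{K_*}-\mathcal I_0$ to $V$, which is negative-definite. Furthermore,
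\begin{align}\label{not_conf}
(\Div\xi)I-\nabla\xi-(\nabla\xi)^{\mathsf T}\ \text{is everywhere a multiple of $I$ only if}\ \xi=0.
\end{align}
Indeed, the Fourier transform of $\nabla\xi+(\nabla\xi)^{\mathsf T}$ has rank at most $2<n$. It follows from~\eqref{not_conf} that there are $B_1,\ldots,B_d\in C_c^\infty$ for which the differentials of $\int B_i\cdot(A_\xi-I)\,dy$ at $\xi=0$ form a basis of~$V^*$.

\begin{lemma}\label{lem_two}
Suppose $K\in\mathcal K$ is sufficiently close to $K_*$, the Hessian of $f_K$ at~$0$ vanishes, and $f_K\not\equiv0$. Then the assertion of Lemma~\ref{lem_model} holds.
\end{lemma}

\begin{proof}
Let $p$ be the lowest nonzero homogeneous term in the Taylor series of $f_K$. Its degree $k$ is at least~3. Given $\sigma\in\R$, $\lambda\in\R^d$ and a small $r>0$, set
\begin{align*}
K_r=(1+r^{k-2}\sigma)K+r^{k-1}\sum_i\lambda_iB_i.
\end{align*}
Since multiples of $K$ lie in $\mathcal K$, Taylor's formula shows that
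\begin{align}\label{limit_poly}
r^{-k}\big(f_{K_r}(r\xi)-f_{K_r}(0)\big)\to p(\xi)+\sigma Q(\xi)+\sum_i\lambda_i\ell_i(\xi)
\end{align}
in $C^2_{\mathrm{loc}}(V)$ as $r\to0$. By the two observations above and the closeness of $K$ to $K_*$, the quadratic form $Q$ is negative-definite, and the linear forms $\ell_i$ span~$V^*$.

Let $\xi_0$ maximize $|p|$ on the ellipsoid $\{Q=-1\}$. By the Lagrange multiplier rule and Euler's identity, $\xi_0$ is a critical point of $p+\sigma Q$ for $\sigma=\frac k2p(\xi_0)\ne0$. The critical value is $\big(1-\frac k2\big)p(\xi_0)\ne0$. The origin is a nondegenerate critical point with value~0. In particular, the Hessian determinant of $p+\sigma Q$ is a nonzero polynomial. Choose $\xi_1$ very close to $\xi_0$ at which it does not vanish, and choose $\lambda$ so that $\xi_1$ is critical for the right-hand side of~\eqref{limit_poly}. As $\lambda$ is small, the critical point near the origin survives. We have two nondegenerate critical points with different values. By~\eqref{limit_poly}, so does $f_{K_r}$ for small~$r$.
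\end{proof}

The following result completes the proof of Lemma~\ref{lem_model}.

\begin{lemma}
There exists $K$ satisfying the hypotheses of Lemma~\ref{lem_two}.
\end{lemma}

\begin{proof}
Assume the contrary. Then $f_{K_*}\equiv0$. Every $u_\xi$ is thus a critical point of $E_{K_*}$ and is smooth. We will reach a contradiction in three steps.

\emph{Step 1: the second-order term is a multiple of $q$.} Fix $B\in\mathcal K$. The Hessian of $f_{(1+\sigma)K_*+\delta B}$ at the origin vanishes for $\sigma=\delta=0$, and its derivative in $\sigma$ is negative-definite. For each small $\delta$, there is thus a unique small $\sigma=\sigma(\delta)$ making its least eigenvalue zero. The field $K(\delta)=(1+\sigma(\delta))K_*+\delta B$ is marginal. By the minimality of $d$, the whole Hessian vanishes. Applying the implicit function theorem to its trace, we see that $\sigma(\delta)$ is analytic.

Our assumption now gives $f_{K(\delta)}\equiv0$. Put $B'=B+\sigma'(0)K_*$. Comparing the coefficients of $\delta$ and $\delta^2$ with the aid of~\eqref{expansion}, we find
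\begin{align}\label{orders}
\int B\cdot(A_\xi-I)\,dy=-\sigma'(0)q(\xi),\qquad m_{B'}(\xi)=-\tfrac12\sigma''(0)q(\xi).
\end{align}
These identities hold on a ball in $V$ that is independent of~$B$.

\emph{Step 2: rapidly oscillating perturbations.} Take orthonormal vectors $\nu$ and $e$ and a function $\chi\in C_c^\infty(\R^n)$. Let $\Pi=\nu\otimes\nu+e\otimes e$, and consider
\begin{align*}
B_\e=\mathcal R\big(-\e^2\chi(y)\cos(\nu\cdot y/\e)\,e\otimes e\big)=\chi(y)\cos(\nu\cdot y/\e)\,\Pi+O(\e).
\end{align*}
By the first identity in~\eqref{orders} and the Riemann--Lebesgue lemma, the corresponding number $\sigma'(0)$ tends to~0. Hence $B_\e'=\chi\cos(\nu\cdot y/\e)\Pi+o(1)$ in~$L^2$.

For a symmetric matrix $D$, let $D^\circ$ be the trace-free part of its restriction, as a bilinear form, to the plane spanned by $\nu$ and~$e$. Thus, $D^\circ\nu=\Pi D\nu-\frac12(\Pi\cdot D)\nu$. Write $G=G_0+K_*$. We claim that
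\begin{align}\label{homog}
\lim_{\e\to0}m_{B'_\e}(\xi)=-\frac12\int\chi^2\,\frac{G^{-1}(A_\xi^\circ\nu,A_\xi^\circ\nu)}{A_\xi\nu\cdot\nu}\,dy.
\end{align}
To see this, substitute $\chi\Pi$ for $B$ and $(P_\xi a)\otimes\nu$ for $\nabla v$ in the integrand of the functional in~\eqref{m_def}. By~\eqref{rank_one}, the result is
\begin{align*}
-2\chi\,a\cdot A_\xi^\circ\nu+(A_\xi\nu\cdot\nu)\,G(a,a).
\end{align*}
It is minimized by $a(y)=\chi G^{-1}A_\xi^\circ\nu/(A_\xi\nu\cdot\nu)$. Define $v_\e=\e\sin(\nu\cdot y/\e)P_\xi a$. The derivative at $v_\e$ of the functional in~\eqref{m_def}, with $B=B_\e'$, has the form
\begin{align*}
v\mapsto\int\cos(\nu\cdot y/\e)\,C\cdot\nabla v\,dy+o(1)\|\nabla v\|_{L^2}.
\end{align*}
Here, $C$ is a smooth compactly supported matrix field independent of $\e$, and $C\nu=0$ by the choice of~$a$. Integration by parts turns the integral into $-\int\cos(\nu\cdot y/\e)\Div C\cdot v\,dy$. By Rellich's theorem, this tends to~0 uniformly on bounded subsets of~$\mathcal H$. Also, $v_\e$ tends to~0 weakly, so its projection onto $V$ tends to~0. Coercivity on $V^\perp$ now shows that the minimizer in~\eqref{m_def} is $v_\e+o(1)$ in~$\mathcal H$. Evaluating the functional at $v_\e$ gives~\eqref{homog}.

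According to~\eqref{orders}, the right-hand side of~\eqref{homog} is a constant multiple of $q(\xi)$. Let $\chi^2$ approach the Dirac measure at a point~$y$. We conclude that, at this point,
\begin{align}\label{rigid}
G^{-1}(A_\xi^\circ\nu,A_\xi^\circ\nu)=\varkappa\,q(\xi)\,(A_\xi\nu\cdot\nu),
\end{align}
with $\varkappa$ depending on $y$, $\nu$ and $e$ but not on~$\xi$.

\emph{Step 3: formula~\eqref{rigid} is impossible.} Fix $\xi\ne0$ and $y$, and write
\begin{align*}
A_{r\xi}(y)=I+rD+r^2D_2+O(r^3),\qquad q(r\xi)=q_2r^2(1+q_3r+O(r^2)).
\end{align*}
By~\eqref{not_conf}, we can choose $y$ and a plane so that $D^\circ\ne0$. Put $R=D_2-\frac12q_3D$. The coefficients of $r^2$ and $r^3$ in~\eqref{rigid} show, after elimination of $\varkappa$, that
\begin{align}\label{poly}
2|\nu|^2\,G^{-1}(D^\circ\nu,R^\circ\nu)=(D\nu\cdot\nu)\,G^{-1}(D^\circ\nu,D^\circ\nu)
\end{align}
for all unit vectors $\nu$ in the plane. By homogeneity, this is an identity of polynomials on the plane. The polynomial $|\nu|^2$ is irreducible over $\R$, and it does not divide $D\nu\cdot\nu$ because $D^\circ\ne0$. It must therefore divide the last factor in~\eqref{poly}. A trace-free symmetric $2\times2$ matrix is a multiple of an orthogonal one. It follows that the restriction of $G^{-1}$ to the plane is a multiple of the Euclidean product. The anticommutator of two trace-free symmetric $2\times2$ matrices is scalar, so $G^{-1}(D^\circ\nu,R^\circ\nu)$ is also a multiple of~$|\nu|^2$. But then~\eqref{poly} implies that $|\nu|^2$ divides $D\nu\cdot\nu$, a contradiction.
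\end{proof}

\subsection{Proof of Lemma~\ref{lem_glue}}\label{sec_glue}

We abbreviate $T_{\e,t}$ to $T$. All the constants below are independent of $\e$ and~$t$. Define
\begin{align*}
\rho(x)=\e+\mathrm{dist}_{g_0}(x,\{p_1,\ldots,p_N\}),\qquad\beta=n-\tfrac94.
\end{align*}
Since $n\ge3$, we have $0<\beta<n-2$ and $2+2\beta>n$. Given a tensor field $u$, consider its components on a coordinate ball around $x$ whose radius is a small fixed multiple of~$\rho(x)$. Let $|u|_{k,x}$ be the $C^{k,\alpha}$ norm of these functions after the ball is dilated to unit size. Put
\begin{align*}
\|u\|_{k,\gamma}=\sup_{x\in M}\rho^\gamma(x)|u|_{k,x}.
\end{align*}

Write $\Phi_j=\id+Y_j$. Let $\chi_j$ be a fixed cut-off function supported in the $j$th chart and equal to~1 near~$p_j$. Our approximate solution is $h=0$, $c=1$ and
\begin{align*}
Z_0=\sum_{j=1}^N\chi_j(x)\,\e_jY_j(x/\e_j).
\end{align*}
By~\eqref{decay} and the definition of $T$,
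\begin{align}\label{Z0}
|Z_0|_{k,x}\le C_k\,\rho\,(\e/\rho)^{n-1},\qquad |T|_{k,x}\le C_k.
\end{align}
The differential of $\varphi_0=\exp Z_0$ and its inverse are uniformly bounded. We seek $Z$ in the form $Z_0+X$ and regard $\mathcal P$ as a function of $U=(h,X,c-1)$. The norms on its domain and its target are
\begin{align*}
\|U\|&=\e^{-1-\beta}\big(\|h\|_{2,\beta}+\|X\|_{2,\beta}+|c-1|\big),\\
\|(e_1,e_2,e_3)\|&=\e^{-1-\beta}\big(\|e_1\|_{0,\beta+2}+\|e_2\|_{0,\beta+2}+|e_3|\big).
\end{align*}

\begin{lemma}\label{lem_est}
For small $\e$ and small $\|U\|$,
\begin{align*}
\|\mathcal P(0)\|\le C\e^{1/4},\qquad \|D\mathcal P(U)-D\mathcal P(0)\|\le C\|U\|.
\end{align*}
\end{lemma}

\begin{proof}
We have $\mathcal P_3(0)=0$ and $\mathcal P_1(0)=\Gamma_{g_0}(T_0-\varphi_0^*T)$. We claim that
\begin{align}\label{error}
|\mathcal P_1(0)|_{0,x}+|\mathcal P_2(0)|_{0,x}\le C(\e/\rho)^{n-1}.
\end{align}
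For $\mathcal P_1$, this follows from~\eqref{Z0}. To treat $\mathcal P_2$, choose $C_0$ so large that $T=T_0$ near $\varphi_0(x)$ whenever $\rho(x)\ge C_0\e$.

In the region $\rho\le C_0\e$ near $p_j$, the expression $\mathcal P_2(0)$ would vanish if $g_0$ and $T_0$ were replaced by their values at $p_j$, because $\Phi_j$ is harmonic. This replacement changes the two tensor fields by $O(\e)$ and their first derivatives by $O(1)$, while the second derivatives of $\varphi_0$ are $O(\e^{-1})$. Thus, $\mathcal P_2(0)=O(1)$ there.

In the region $\rho\ge C_0\e$, we use the harmonicity of $\id:(M,g_0)\to(M,\pm T_0)$. It shows that the tension field of $\varphi_0$ in the $j$th chart equals
\begin{align*}
\Delta Z_0+O\big(\rho^2|\nabla^2Z_0|+|\nabla Z_0|+|Z_0|\big),
\end{align*}
with $\Delta$ the Euclidean Laplacian. The term $\Delta Z_0$ vanishes where $\chi_j$ is locally constant and is $O(\e^{n-1})$ elsewhere. The same bounds hold for derivatives in the dilated coordinates, which proves~\eqref{error}. The first inequality of the lemma follows, since
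\begin{align*}
\e^{-1-\beta}\rho^{\beta+2}(\e/\rho)^{n-1}=\e^{1/4}\rho^{3/4}.
\end{align*}

To prove the second one, work on a dilated ball, treating $\rho=\rho(x)$ as a constant. Observe that
\begin{align*}
|h|_{2,x}+|X|_{2,x}+|c-1|\le C\rho\|U\|.
\end{align*}
On this ball,
\begin{align*}
\mathcal P_1=\rho^{-2}F_1(h)+F_2(h,X/\rho,c),\qquad \mathcal P_2=\rho^{-1}F_3(h,X/\rho).
\end{align*}
By~\eqref{Z0}, the maps $F_i$ from $C^{2,\alpha}$ to $C^{0,\alpha}$ have uniformly bounded first and second derivatives. Hence the second derivatives of $\rho^2\mathcal P_1$ and $\rho^2\mathcal P_2$ with respect to $(h,X,c)$ are bounded by $C/\rho$. The desired inequality follows from the mean value theorem.
\end{proof}

\begin{lemma}\label{lem_inv}
For small $\e$, the operator $D\mathcal P(0)$ is invertible, and the norm of its inverse is bounded uniformly.
\end{lemma}

\begin{proof}
The index being~0, it suffices to establish a uniform a priori estimate. The factor $\e^{-1-\beta}$ appears in both norms, and we drop it in this proof. Suppose the estimate fails. Using the Schauder estimates on the dilated balls, we obtain sequences $\e\to0$, $t$ and $\dot U=(\dot h,\dot X,\dot c)$ such that $\dot U$ is bounded, $D\mathcal P(0)\dot U\to0$, and
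\begin{align}\label{normal}
\sup_M\rho^\beta\big(|\dot h|+|\dot X|\big)+|\dot c|=1.
\end{align}
We pass to subsequences without further comment. In particular, $t$ converges.

On compact subsets of $M\setminus\{p_1,\ldots,p_N\}$, the sequence $\dot U$ converges in $C^2$ to a solution of the linearized system at $(0,0,1;T_0)$. The limit is $O(|x|^{-\beta})$ near each $p_j$. As $\beta<n-2$, it solves the system in the sense of distributions on all of $M$ and is therefore smooth. The condition coming from $\mathcal P_3$ passes to the limit by dominated convergence. Lemma~\ref{lem_gauge} and the equality $\mathcal N(g_0)=\R g_0$ show that the limit is zero.

Thus, $\dot c\to0$, and the supremum in~\eqref{normal} is attained at points $x_\e$ converging to some~$p_j$. Dilate the $j$th chart by the factor $\rho(x_\e)^{-1}$, and multiply the components of $\dot h$ and $\dot X$ by $\rho(x_\e)^\beta$. In the resulting system, all the terms that couple $\dot h$, $\dot X$ and $\dot c$ carry positive powers of $\rho(x_\e)$; this is evident from the formulas involving $F_1$, $F_2$ and~$F_3$. We obtain a nonzero limit $(h_\infty,X_\infty)$ solving a decoupled system. There are two cases.

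If $\rho(x_\e)/\e\to\infty$, then $h_\infty$ and $X_\infty$ solve homogeneous second-order elliptic systems with constant coefficients on $\R^n\setminus\{0\}$ and are $O(|x|^{-\beta})$. The singularity is removable as before. Liouville's theorem implies that both vanish.

If $\rho(x_\e)/\e$ stays bounded, the limit is defined on $\R^n$ and is $O((1+|x|)^{-\beta})$. Again, $h_\infty=0$. Up to a dilation, $X_\infty$ solves the linearized harmonic map equation at~$\Phi_j$. Its components are harmonic outside a compact set and tend to~0, so $X_\infty\in\mathcal H$. Since $\Phi_j$ is nondegenerate, $X_\infty=0$. Both cases lead to a contradiction.
\end{proof}

By Lemmas~\ref{lem_est} and~\ref{lem_inv}, the map $U\mapsto U-D\mathcal P(0)^{-1}\mathcal P(U)$ is a contraction of a ball of radius $C\e^{1/4}$. Its fixed point solves $\mathcal P(U)=0$ and depends continuously on~$t$. The operator $D\mathcal P$ is invertible there. We have
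\begin{align}\label{sol_bound}
\rho^{-1}(|h|+|X|)+|\nabla h|+|\nabla X|\le C\e^{1/4}(\e/\rho)^{1+\beta}.
\end{align}
This implies statements~1 and~2 of Lemma~\ref{lem_glue}. It also shows that $\varphi$ is a local diffeomorphism. Being homotopic to the identity, $\varphi$ is a diffeomorphism.

It remains to derive~\eqref{c_exp}. Since $2+2\beta>n$ and $2(n-1)>n$, estimates~\eqref{Z0} and~\eqref{sol_bound} yield
\begin{align}\label{L2}
\|h\|_{H^1}^2+\|X\|_{H^1}^2+\|Z_0\|_{L^2}^2=o(\e^n),\qquad
\|\nabla Z_0\|_{L^2}^2+\|\varphi^*T-T_0\|_{L^2}^2=O(\e^n).
\end{align}
Integrating the trace of the equality $\Ric(g)=c\varphi^*T$, we obtain
\begin{align}\label{trace}
(c-1)\int_M\tr_g\varphi^*T\,dV_g=\int_M(\Sc_g-\tr_gT_0)\,dV_g-\int_M\tr_g(\varphi^*T-T_0)\,dV_g.
\end{align}
The integral on the left tends to $\varsigma\Theta$. The first integral on the right, as a functional of $g$, vanishes at $g_0$ together with its first variation, because $\Ric(g_0)=T_0$. After integration by parts, its integrand depends only on $h$ and $\nabla h$. It is thus $O(\|h\|_{H^1}^2)=o(\e^n)$. In the last integral, replacing $g$ by $g_0$ causes an error $o(\e^n)$ by~\eqref{L2}. We split what remains into two parts:
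\begin{align*}
\int_M\tr_{g_0}(\varphi^*T_0-T_0)\,dV_{g_0}+\int_M\tr_{g_0}\varphi^*(T-T_0)\,dV_{g_0}.
\end{align*}

Let $\nabla$ be the connection of the auxiliary metric. As $\nabla Z$ is bounded,
\begin{align*}
\varphi^*T_0-T_0=\mathcal L_ZT_0+T_0(\nabla Z,\nabla Z)+O\big(|Z|^2+|Z||\nabla Z|\big).
\end{align*}
The trace of $\mathcal L_ZT_0$ integrates to zero by the Bianchi identity for~$g_0$. Using~\eqref{L2}, dilating the charts and applying dominated convergence, we see that the first part equals
\begin{align*}
\sum_{j=1}^N\e_j^n\int_{\R^n}\sum_iT_0(p_j)(\partial_iY_j,\partial_iY_j)\,dx+o(\e^n).
\end{align*}
The integrand of the second part is supported in balls of radius $C\e$ around the points~$p_j$. By statement~2 of Lemma~\ref{lem_glue}, this part equals
\begin{align*}
\varsigma\sum_{j=1}^N\e_j^n\int_{\R^n}\sum_iK_j(\Phi_j)(\partial_i\Phi_j,\partial_i\Phi_j)\,dx+o(\e^n).
\end{align*}
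The sum of the two is $\varsigma\sum_j\e_j^nE_{K_j}(\Phi_j)+o(\e^n)$. Substituting it into~\eqref{trace}, we arrive at~\eqref{c_exp}. This completes the proof of Lemma~\ref{lem_glue}.

\begin{thebibliography}{99}

\bibitem{AP06}
C. Arezzo, F. Pacard, Blowing up and desingularizing constant scalar curvature K\"ahler manifolds, Acta Math.~196 (2006) 179--228.

\bibitem{B87}
A. Besse, Einstein manifolds, Springer-Verlag, Berlin, 1987.

\bibitem{Bu19}
T. Buttsworth, The prescribed Ricci curvature problem on three-dimensional unimodular Lie groups, arXiv:1607.03233.

\bibitem{BP19}
T. Buttsworth, A. Pulemotov, The prescribed Ricci curvature problem for homogeneous metrics, arXiv:1911.08214.

\bibitem{D81}
D.M. DeTurck, Existence of metrics with prescribed Ricci curvature: local theory, Invent. Math.~65 (1981) 179--207.

\bibitem{D85}
D.M. DeTurck, Prescribing positive Ricci curvature on compact manifolds, Rend. Sem. Mat. Univ. Politec. Torino~43 (1985) 357--369.

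\bibitem{DK84}
D.M. DeTurck, N. Koiso, Uniqueness and non-existence of metrics with prescribed Ricci curvature, Ann. Inst. H.~Poincar\'e Anal. Non Lin\'eaire~1 (1984) 351--359.

\bibitem{H84}
R.S. Hamilton, The Ricci curvature equation, in: S.-S.~Chern (Ed.), Seminar on nonlinear partial differential equations, Springer-Verlag, New York, 1984, pp.~47--72.

\bibitem{LW}
J. Lauret, C.E. Will, Prescribing Ricci curvature on homogeneous spaces, arXiv:2010.03643.

\bibitem{L94}
J. Lohkamp, Metrics of negative Ricci curvature, Ann. of Math.~140 (1994) 655--683.

\bibitem{L95}
J. Lohkamp, Curvature $h$-principles, Ann. of Math.~142 (1995) 457--498.

\bibitem{P11}
A. Pulemotov, Metrics with prescribed Ricci curvature near the boundary of a manifold, Math. Ann.~357 (2013) 969--986.

\bibitem{P13}
A. Pulemotov, The Dirichlet problem for the prescribed Ricci curvature equation on cohomogeneity one manifolds, arXiv:1303.2419.

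\bibitem{PZ}
A. Pulemotov, W. Ziller, On the variational properties of the prescribed Ricci curvature functional, arXiv:2110.14129.

\bibitem{T90}
L. Tartar, $H$-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations, Proc. Roy. Soc. Edinburgh Sect.~A 115 (1990) 193--230.

\bibitem{Y78}
S.-T. Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation,~I, Comm. Pure Appl. Math.~31 (1978) 339--411.

\end{thebibliography}
\end{document}
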